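\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\NS}{NS}
\newcommand{\ra}{\rightarrow}
\newcommand{\dra}{\dashrightarrow}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}

\title[Exotic isogenies between K3 surfaces]{On isogenies between K3 surfaces
which come neither from quotients nor from fibrations}
\author{Claude}
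\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The known dominant rational maps between K3 surfaces are compositions of maps
of two kinds: those induced by finite groups acting on a K3 or Abelian surface,
and those which respect genus one fibrations. We prove that there are others.
We construct a one-dimensional family of K3 surfaces with a rational self-map
of degree $9$ whose monodromy group is the symmetric group $S_9$, and no
iterate of which is such a composition. The tool is a general theorem which
deforms an isogeny in directions where its branch curves do not deform.

We also prove that the known maps suffice on the level of Hodge isometries: two
K3 surfaces with a genus one fibration are Hodge isogenous if and only if they
are joined by a chain of rational maps of square degree.
\end{abstract}
\maketitle

\section{Introduction}
A dominant rational map between K3 surfaces is called an isogeny, after Inose
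\cite{I}. It pulls a symplectic form back to a symplectic form, so it is
\'etale wherever it is defined, and this makes isogenies of degree greater than
one hard to produce. Two sources are known. The first is given by the maps
$V/H\dra V/G$, where $H\subset G$ are finite groups acting on a K3 or Abelian
surface $V$. It includes the quotients by symplectic automorphisms and the maps
between Kummer surfaces of isogenous Abelian surfaces. The second is given by
the maps which respect genus one fibrations, such as fiberwise isogenies, maps
to the Jacobian fibration and base changes. We call the isogenies of these two
kinds \emph{classical}.

Much has been obtained by composing classical isogenies. In this way Inose
\cite{I}, Nikulin \cite{N3} and Ma \cite{Ma1,Ma2} studied, for large Picard
number, \v{S}afarevi\v{c}'s question whether the existence of an isogeny can be
read off from the periods. Camere and Garbagnati \cite{CG} composed symplectic
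quotients to obtain non Galois isogenies on large families, as well as infinite
towers of isogenous surfaces. Further examples are in \cite{BSV,GP,vGS}, and
the available constructions are listed in \cite[Section 3]{L}. The self-maps
discussed in \cite{D,Ch} come from Kummer structures or elliptic fibrations,
and non-existence statements for very general polarized K3 surfaces are given
in \cite{Ch,KK}. To our knowledge every isogeny in the literature is a
composition of classical ones, and one could expect that there are no others.

Our main result shows that this expectation is false, even for self-maps and
even in families. Call an isogeny \emph{exotic} if it is not a composition of
classical isogenies. In Section \ref{sec: example} we prove the following (see
Theorems \ref{thm: self-map} and \ref{thm: exotic}, Corollary
\ref{cor: dynamics} and Proposition \ref{prop: lattice}).

\medskip
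{\bf Theorem }{\it There is a one-dimensional family of projective K3 surfaces
$Y_t$, whose very general member has Picard number $19$, and there are
isogenies $f_t:Y_t\dra Y_t$ of degree $9$ with the following properties.
\begin{itemize}
\item The monodromy group of $f_t$ is $S_9$. In particular $f_t$ is not a
composition of two rational maps of smaller degree.
\item The Galois closure of $f_t$ is a surface of general type.
\item Every iterate $f_t^k$, $k\geq 1$, is exotic and preserves no pencil of
curves.
\end{itemize}}
\medskip

The maps $f_t$ are deformations of a classical isogeny, although none of the
branch curves of that isogeny deforms to $Y_t$. After the preliminaries of
Section \ref{sec: prelim}, we explain in Section \ref{sec: deform} how this can
happen. One chooses disjoint smooth rational curves on the target and performs
a flop along only some of the components of their preimages. The branch curves
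then acquire new classes, and Theorem \ref{thm: deform} deforms the isogeny
along families in which these new classes stay algebraic. The local geometry is
that of the flop of Atiyah \cite{A} and Burns--Rapoport \cite{BR}, and the
statement is suggested by Voisin's theorem on deformations of Lagrangian
subvarieties \cite{V}. We apply it to the multiplication by $\sqrt{-3}$ on a
Kummer surface, using the configuration of four elliptic curves studied by
Hirzebruch in \cite{Hi}.

Section \ref{sec: Hodge} compares isogenies with Hodge isogenies, as in
\cite[Section 2.3]{CG}. Hodge isogenies are known to be induced by algebraic
correspondences \cite{Mu,N2,Bu,Hu2}, but these correspondences need not be
rational maps. Ma \cite[Corollary 1.3]{Ma1} proved that two Hodge isogenous K3
surfaces of Picard number at least $13$ are dominated by a third one. Allowing
longer chains, we obtain the following (see Theorem \ref{thm: chain}).

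\medskip
{\bf Theorem }{\it Let $X$ be a K3 surface with a genus one fibration, for
example any K3 surface of Picard number at least $5$. A K3 surface $Y$ is Hodge
isogenous to $X$ if and only if $X$ and $Y$ are joined by a chain of isogenies
of square degree.}
\medskip

We do not classify the exotic isogenies. In particular we do not know whether
indecomposable ones exist in arbitrarily large degree, or for small Picard
number.

\section{Preliminary results}\label{sec: prelim}
We work over $\C$. K3 surfaces are projective, except possibly for the fibers
of a deformation. For general facts about them we refer to \cite{Hu1}.

\subsection{Classical isogenies}
Let $\varphi:X\dra Y$ be an isogeny. Its \emph{monodromy group} is the Galois
group of the Galois closure of $\C(X)/\C(Y)$. Let $\pi:Z\ra X$ be a sequence of
blow ups such that $g:=\varphi\circ\pi$ is a morphism. We put
$\varphi^*:=\pi_*g^*$ on cohomology. The form $g^*\omega_Y$ is a non zero
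multiple of $\pi^*\omega_X$, so $g$ and $\pi$ have the same ramification
divisor. In particular $\varphi$ contracts no curve.

\begin{definition}\label{def: classical}
An isogeny $\varphi:X\dra Y$ is classical if one of the following holds:
\begin{itemize}
\item[(Q)] there are a K3 or Abelian surface $V$ and finite groups
$H\subset G$ of automorphisms of the variety $V$ such that $\varphi$ is
birationally equivalent to $V/H\ra V/G$;
\item[(F)] there are genus one fibrations on $X$ and $Y$ such that $\varphi$
maps a general fiber onto a fiber.
\end{itemize}
It is exotic if it is not a composition of classical isogenies.
\end{definition}

By the components of $X\times_YX$ we mean the surfaces, up to birational
equivalence, whose function fields are the factors of
$\C(X)\otimes_{\C(Y)}\C(X)$.

\begin{lemma}\label{lemma: classical}
If $\varphi:X\dra Y$ is classical, no component of $X\times_YX$ is of general
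type.
\end{lemma}
\proof In case (Q) every component is dominated by $V$. In case (F), let
$(x,x')$ be a general point of a component. The fibers $F_x$ and $F_{x'}$
through $x$ and $x'$ are \'etale covers of the same smooth fiber $F$ of $Y$. So
$F_x\times_FF_{x'}$ is a disjoint union of curves of genus one, and the
component is covered by such curves.\endproof

\subsection{Families of K3 surfaces}
We denote by $\Delta$ a disc centered at $0\in\C$, which we shrink when needed.
A deformation of a K3 surface $Y$ is a proper smooth family $\cY\ra\Delta$ with
$Y_0=Y$. We identify $H^2(Y_t,\Z)=H^2(\cY,\Z)=H^2(Y,\Z)$, and we write
$\omega_t\in H^2(Y,\C)$ for the class of a symplectic form on $Y_t$, depending
holomorphically on $t$. By the local Torelli theorem, every germ of holomorphic
map $t\mapsto[\omega_t]$ to the period domain which starts at the period of $Y$
comes from a deformation of $Y$. This deformation is unique up to an
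isomorphism which is the identity on $Y$.

\begin{lemma}\label{lemma: normal}{\rm (Cf. \cite{BR})}
Let $C\subset Y$ be a smooth rational curve such that $\omega_t\cdot C$ has a
simple zero at $t=0$. Then $N_{C/\cY}\simeq\cO(-1)^{\oplus2}$.
\end{lemma}
\proof The class of the extension
$0\ra N_{C/Y}\ra N_{C/\cY}\ra\cO_C\ra0$ is the image of the Kodaira--Spencer
class in $H^1(C,N_{C/Y})$. The symplectic form identifies $N_{C/Y}$ with
$\Omega^1_C=\cO(-2)$, and it identifies this image with the derivative of
$\omega_t\cdot C$ at $0$, up to a non zero constant. Hence the extension does
not split.\endproof

We will also use the following contraction criterion.

\begin{theorem}\label{thm: FN}{\rm (Nakano, Fujiki--Nakano \cite{FN})}
Let $S$ be a smooth divisor in a complex manifold $M$, and let $S\ra D$ be a
$\mathbb{P}^1$-bundle such that $\cO_M(S)$ has degree $-1$ on its fibers. Then
$M$ is the blow up of a complex manifold along a submanifold isomorphic to $D$,
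with exceptional divisor $S\ra D$.
\end{theorem}

\section{Deformations of isogenies by partial flops}\label{sec: deform}
The main result of this section is Theorem \ref{thm: deform}. We first state
it, then we prove a lemma on the extension of finite covers, and finally we
give the proof.

\subsection{Simple isogenies}

\begin{definition}
An isogeny $\varphi:X\dra Y$ is simple if there is a finite set $P\subset X$,
with blow up $\pi:Z\ra X$, such that $g=\varphi\circ\pi$ is a finite morphism
which maps each exceptional curve $E_p$, $p\in P$, isomorphically onto a curve
$B_p\subset Y$.
\end{definition}

The curves $B_p$ need not be distinct. The ramification divisor of $g$ is
$\sum_pE_p$. So $g$ is \'etale outside the $E_p$, and near a point of $E_p$ it
is the double cover $z^2=b_p$, where $b_p$ is a local equation of the smooth
curve $B_p$.

Fix a simple isogeny, and fix pairwise disjoint smooth rational curves
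$C_1,\ldots,C_r$ on $Y$ such that
\begin{equation}\label{eq: transversal}
B_p\cdot C_i\in\{0,1\}\quad\mbox{for all }p\mbox{ and }i.
\end{equation}
The curve $g^{-1}(C_i)$ is then smooth. Its map to $C_i$ is simply ramified at
its intersection points with the $E_p$, and unramified elsewhere. Choose
decompositions
$$g^{-1}(C_i)=D_i\sqcup D_i'$$
into unions of connected components. Since $E_p\cdot g^*C_i=B_p\cdot C_i$, the
number $\mu_{pi}:=E_p\cdot D_i$ is $0$ or $1$. Put
\begin{equation}\label{eq: beta}
\beta_p:=B_p+\sum_i\mu_{pi}C_i.
\end{equation}
This is a reduced connected curve on $Y$.

\begin{theorem}\label{thm: deform}
Let $\cY\ra\Delta$ be a deformation of $Y$ such that
\begin{itemize}
\item[(i)] $\omega_t\cdot\beta_p=0$ for all $t\in\Delta$ and $p\in P$;
\item[(ii)] $\omega_t\cdot C_i$ has a simple zero at $t=0$ for all $i$.
\end{itemize}
After shrinking $\Delta$, there is a deformation $\cX\ra\Delta$ of $X$ with the
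following property. For each $t\neq0$ there are a blow up $\pi_t:Z_t\ra X_t$ at
$|P|$ distinct points, with exceptional curves $E_{p,t}$, and a finite morphism
$g_t:Z_t\ra Y_t$ of the same degree as $\varphi$, such that:
\begin{itemize}
\item[(a)] $g_t$ maps $E_{p,t}$ isomorphically onto a smooth rational curve
$B_{p,t}$ of class $\beta_p$;
\item[(b)] the map $\varphi_t:=g_t\circ\pi_t^{-1}$ satisfies
\begin{equation}\label{eq: pullback}
\varphi_t^*\alpha=\varphi^*\alpha+\sum_i(\alpha\cdot C_i)\,\pi_*D_i
\quad\mbox{for all }\alpha\in H^2(Y,\C).
\end{equation}
\end{itemize}
\end{theorem}

If $Y_t$ is projective then so are $Z_t$ and $X_t$, and $\varphi_t$ is a simple
isogeny.

\begin{remark}{\rm If $D_i=g^{-1}(C_i)$ for all $i$, then $\beta_p$ is the
image of $B_p$ under the reflections in the $C_i$, and the theorem describes an
ordinary deformation of $\varphi$ followed by a flop of $\cY$. If $D_i$ is only
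a part of the preimage, two points with $B_p=B_q$ may have
$\beta_p\neq\beta_q$. Then one branch curve splits into several, and the
monodromy group can grow.}\end{remark}

\subsection{Extension of finite covers}

\begin{lemma}\label{lemma: extension}
Let $\cW\ra\Delta$ be a proper flat map from a complex manifold, with reduced
central fiber $W_0$. Let $\cB_p\subset\cW$, $p\in P$, be finitely many smooth
divisors containing no component of $W_0$, and let $b_p$ denote a local
equation of $\cB_p$. Let $G_0:\widehat Z\ra W_0$ be a finite morphism and let
$R_p\subset\widehat Z$ be pairwise disjoint closed subsets such that:
\begin{itemize}
\item $G_0$ is a local isomorphism outside the $R_p$;
\item near each point of $R_p$, $G_0$ is the double cover $z^2=b_p|_{W_0}$ and
$R_p=\{z=0\}$.
\end{itemize}
Then, after shrinking $\Delta$, $G_0$ is the restriction over $W_0$ of a finite
flat morphism $G:\cZ\ra\cW$ from a complex manifold. Moreover there are
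pairwise disjoint smooth divisors $\cR_p\subset\cZ$ with
$\cR_p\cap\widehat Z=R_p$, such that $G$ is a local isomorphism outside them
and is locally the double cover $z^2=b_p$ along $\cR_p=\{z=0\}$.
\end{lemma}
\proof Near a point of $\widehat Z$ there is an evident extension of $G_0$: an
open subset of $\cW$ if the point lies on no $R_p$, and the double cover
$z^2=b_p$ if it lies on $R_p$. We claim that, at each point, two such germs are
isomorphic over $\cW$ by a unique isomorphism inducing the identity on
$\widehat Z$.

This is clear outside the $R_p$. At a point of $R_p$ the two germs are
isomorphic over $\cW$, because units have local square roots. Let $\cO$ be the
local ring of either $\cW$ or $W_0$ at the image point. An automorphism of the
$\cO$-algebra $\cO[z]/(z^2-b_p)$ sends $z$ to $u+vz$ with $v$ a unit. Squaring
gives $u=0$ and $v^2b_p=b_p$. Since $b_p$ is not a zero divisor, $v=\pm1$. So
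restriction to $W_0$ is a bijection on automorphisms, and the claim follows.

By the claim, the local extensions glue to a sheaf of algebras on
$\widehat Z$. Its direct image is a locally free algebra of finite rank over
the sheaf of germs of holomorphic functions on $\cW$ along $W_0$. Since $W_0$
is compact, this algebra extends to a neighborhood of $W_0$, and we let $\cZ$
be its analytic spectrum. The required local descriptions hold near
$\widehat Z$, so by properness they hold over a smaller disc. They show that
$\cZ$ is smooth.\endproof

\subsection{Proof of Theorem \ref{thm: deform}}
We blow up the curves $C_i$ in $\cY$ and construct a cover of the new central
fiber. Then we extend this cover and contract the extra components.

\subsubsection{The branch divisors}
By (i) and the exponential sequence, $\cO_Y(\beta_p)$ extends to a line bundle
on $\cY$. Since $\beta_p$ is reduced and connected,
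$h^1(\cO_Y(\beta_p))=h^1(\cO_Y(-\beta_p))=0$. So the section defining $\beta_p$
extends, and we obtain a divisor $\cA_p\subset\cY$ with $\cA_p|_Y=\beta_p$.

Let $\sigma:\cW\ra\cY$ be the blow up of the curves $C_i$, with exceptional
divisors $Q_i$. The central fiber is the reduced normal crossing divisor
$W_0=Y\cup\bigcup_iQ_i$. By (ii) and Lemma \ref{lemma: normal},
$Q_i\simeq\mathbb{P}^1\times\mathbb{P}^1$ has normal bundle $\cO(-1,-1)$. Thus
the smooth curve $Y\cap Q_i=C_i$ has bidegree $(1,1)$ on $Q_i$. We can
therefore write
$$Q_i=C_i\times C_i,$$
where $\sigma$ is the first projection and $Y\cap Q_i$ is the diagonal.

The divisor $\cB_p:=\sigma^*\cA_p-\sum_i\mu_{pi}Q_i$ is effective, and
$\cB_p|_Y=B_p$. In particular it contains no component of $W_0$. The diagonal
is ample on $Q_i$, so $\cB_p$ is disjoint from $Q_i$ if $B_p\cdot C_i=0$.
Suppose instead that $B_p\cap C_i=\{y\}$. Then $\cB_p|_{Q_i}$ cuts the reduced
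point $(y,y)$ on the diagonal, so it is one of the two rulings through this
point. Its degree on a fiber of $\sigma$ is $\mu_{pi}$. Hence
\begin{equation}\label{eq: rulings}
\cB_p|_{Q_i}=\begin{cases}
C_i\times\{y\}&\mbox{if }\mu_{pi}=1,\\
\{y\}\times C_i&\mbox{if }\mu_{pi}=0.
\end{cases}
\end{equation}
The restriction of $\cB_p$ to each component of $W_0$ is smooth, so $\cB_p$ is
smooth after shrinking $\Delta$. Its central fiber is a reduced nodal tree of
rational curves. Thus for small $t\neq0$ its fiber $B_{p,t}\subset Y_t$ is a
smooth rational curve of class $\beta_p$.

\subsubsection{The cover of the central fiber}
Put
$$S_i:=C_i\times D_i,\qquad S_i':=D_i'\times C_i,$$
and map these surfaces to $Q_i$ by $\mathrm{id}\times g$ and
$g\times\mathrm{id}$ respectively. So the two parts of $g^{-1}(C_i)$ are
attached to different factors of $Q_i$. By rulings of $S_i$ and $S_i'$ we mean
the fibers of their projections to $D_i$ and $D_i'$.

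The preimages of the diagonal are sections of these projections, which we
identify with $D_i$ and $D_i'$. We glue $S_i$ and $S_i'$ transversally to $Z$
along these curves. This gives a normal crossing surface and a finite morphism
$$G_0:\widehat Z=Z\cup\bigcup_i\left(S_i\sqcup S_i'\right)\longrightarrow W_0.$$
Let $R_p$ be the union of $E_p$ and of the rulings which meet it. A ruling
meets $Z$ in a single point, so the $R_p$ are pairwise disjoint. If
$B_p\cap C_i=\{y\}$, the point of $E_p$ over $y$ lies on $D_i$ when
$\mu_{pi}=1$ and on $D_i'$ when $\mu_{pi}=0$. Comparing with
\eqref{eq: rulings}, we see that $G_0$ maps $R_p$ bijectively onto
$\cB_p\cap W_0$.

We check the hypotheses of Lemma \ref{lemma: extension}. The restriction of
$G_0$ to each component of $\widehat Z$ is \'etale outside the $R_p$, and along
$R_p$ it is locally obtained by extracting a square root of $b_p$. The preimage
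of the double locus of $W_0$ is the double locus of $\widehat Z$, so $G_0$ is a
local isomorphism outside the $R_p$. At a point of $R_p$ on a double curve, we
have a square root of $b_p$ on each of the two components. They agree up to
sign on the germ of the double curve, and we choose the signs so that they
agree. Together they identify the germ of $\widehat Z$ with the double cover
$z^2=b_p|_{W_0}$.

The lemma now gives $G:\cZ\ra\cW$ and divisors $\cR_p$. For $t\neq0$, let
$g_t:Z_t\ra Y_t$ be the fiber of $G$ and put $E_{p,t}:=\cR_p\cap Z_t$. The
degree of $g_t$ is that of $g$. The map $\cR_p\ra\cB_p$ is finite, \'etale and
bijective over $0$, so it is an isomorphism. Thus $g_t$ maps $E_{p,t}$
isomorphically onto $B_{p,t}$.

\subsubsection{The contractions}
The divisor $\widehat Z$ is a fiber of $\cZ\ra\Delta$. So a ruling $\ell$ of
$S_i$ satisfies $S_i\cdot\ell=-Z\cdot\ell=-1$, and the same holds for $S_i'$.
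By Theorem \ref{thm: FN} there is a blow down $\tau:\cZ\ra\cZ'$ onto a manifold
which contracts all the rulings. The function $t$ descends to $\cZ'$. Its pull
back vanishes to order one along the exceptional divisors, and the strict
transform $Z$ of its zero locus contains no ruling. So $dt$ vanishes nowhere on
the centers of $\tau$. Hence $\cZ'\ra\Delta$ is a smooth family with central
fiber $Z$, and its other fibers are the $Z_t$.

The divisor $\tau(\cR_p)$ meets $Z$ in $E_p$. The multiplicity is one, because
$\tau$ is an isomorphism near a general point of $E_p$. So $\tau(\cR_p)$ is a
$\mathbb{P}^1$-bundle over $\Delta$, and its normal bundle has degree
$E_p^2=-1$ on the fibers. Contracting these disjoint divisors onto sections by
Theorem \ref{thm: FN}, we obtain a deformation $\cX\ra\Delta$ of $X$. The
induced map $\pi_t:Z_t\ra X_t$ is a blow up at distinct points, with
exceptional curves $E_{p,t}$. This proves (a).

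\subsubsection{The action on cohomology}
Given $\alpha\in H^2(\cY,\C)$, put
$$\gamma:=G^*\sigma^*\alpha+\sum_i(\alpha\cdot C_i)[S_i]\in H^2(\cZ,\C).$$
The map $\sigma\circ G$ sends a ruling of $S_i$ isomorphically onto $C_i$, and
it contracts the rulings of $S_i'$. So $\gamma$ has degree zero on all the
rulings, and it is the pull back of a class on $\cZ'$. Its restriction to $Z_t$
is $g_t^*\alpha$, and its restriction to $Z$ is
$g^*\alpha+\sum_i(\alpha\cdot C_i)D_i$. These two classes therefore correspond
to each other in the smooth family $\cZ'$. Pushing them forward to $X_t$ and to
$X$ gives \eqref{eq: pullback}.\qed

\section{Exotic self-maps of degree nine}\label{sec: example}
Condition (i) of Theorem \ref{thm: deform} is a system of $|P|$ linear
equations on the period, and condition (ii) excludes its obvious solutions. In
this section we describe a case with $64$ equations in which both conditions
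can be met.

\subsection{The multiplication by $\sqrt{-3}$ on a Kummer surface}
Let $\zeta=e^{2\pi i/3}$ and $A=(\C/\Z[\zeta])^2$. Following \cite{Hi}, let
$\Gamma_1,\ldots,\Gamma_4\subset A$ be the elliptic curves through the origin
with directions
$$(1,0),\quad(0,1),\quad(1,1),\quad(1,-\zeta).$$
The determinant of any two of these vectors is a unit of $\Z[\zeta]$. So for
$j\neq l$ the sum map $\Gamma_j\times\Gamma_l\ra A$ is an isomorphism.

Let $Y$ be the Kummer surface of $A$, with exceptional curves $N_a$,
$a\in A[2]$. The projection $A\ra A/\Gamma_j$ induces an elliptic fibration on
$Y$, whose fiber class we denote by $F_j$. Let $C_{a,j}\subset Y$ be the image
of the strict transform of $a+\Gamma_j$. It is a smooth rational curve which
depends only on $j$ and on $a$ modulo $\Gamma_j[2]$, so there are $16$ such
curves. They are the central components of fibers of type $I_0^*$:
\begin{equation}\label{eq: fiber}
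F_j=2C_{a,j}+\sum_{b\in a+\Gamma_j[2]}N_b.
\end{equation}

\begin{lemma}\label{lemma: configuration}
The $16$ curves $C_{a,j}$ are pairwise disjoint. One has $N_b\cdot C_{a,j}=1$
if $b\in a+\Gamma_j[2]$ and $N_b\cdot C_{a,j}=0$ otherwise. At most one $N_b$
meets two given distinct curves $C_{a,j}$.
\end{lemma}
\proof Distinct translates of $\Gamma_j$ are disjoint. If $j\neq l$, the curves
$a+\Gamma_j$ and $a'+\Gamma_l$ meet transversally in a single point. Both are
invariant under $-1$, so this point lies in $A[2]$, and blowing it up separates
them. This gives the first and the last statement. The second is the shape of
the fiber \eqref{eq: fiber}.\endproof

Let $\theta:A\ra A$ be the multiplication by $\sqrt{-3}=1+2\zeta$. It is the
identity on $A[2]$, and its kernel is $K\simeq(\Z/3\Z)^2$. The groups
$K_j:=K\cap\Gamma_j$ have order $3$ and pairwise trivial intersections. The
construction rests on the resulting partition
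\begin{equation}\label{eq: partition}
K\setminus\{0\}=\bigsqcup_{j=1}^4\left(K_j\setminus\{0\}\right).
\end{equation}
Write $K_j=\{0,\pm k_j\}$, and let $p_{a,j}\in Y$ be the image of $a\pm k_j$.
These $64$ points are distinct. Let $\pi:Z\ra Y$ be their blow up, and let
$\varphi:Y\dra Y$ be the isogeny of degree $9$ induced by $\theta$.

\begin{lemma}\label{lemma: data}
The isogeny $\varphi$ is simple, with $P=\{p_{a,j}\}$ and $B_{p_{a,j}}=N_a$.
The curve $g^{-1}(C_{a,j})$ is the disjoint union of the strict transform
$D_{a,j}$ of $C_{a,j}$ and of the strict transform $D'_{a,j}$ of a smooth fiber
in $|F_j|$. For these decompositions, the curve \eqref{eq: beta} attached to
$p_{a,j}$ is
$$\beta_{a,j}=N_a+C_{a,j}.$$
\end{lemma}
\proof The map $\theta$ lifts to a finite \'etale map from the blow up of $A$
at $\theta^{-1}(A[2])=A[2]\oplus K$ to the blow up of $A$ at $A[2]$. Dividing
by $-1$ gives a finite morphism $g:Z\ra Y$. It maps the exceptional curve over
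$p_{a,j}$ isomorphically onto $N_a$.

The preimage $\theta^{-1}(a+\Gamma_j)$ consists of $a+\Gamma_j$ and of two
other translates of $\Gamma_j$, which are exchanged by $-1$. This gives the
description of $g^{-1}(C_{a,j})$.

Finally, the orders of $A[2]$ and $K$ are coprime. So $a+k_j\in a'+\Gamma_l$ if
and only if $a-a'\in\Gamma_l$ and $k_j\in\Gamma_l$. Hence $C_{a,j}$ is the only
one of the $16$ curves which passes through $p_{a,j}$.\endproof

Let $N$ be the sum of the $16$ curves $N_a$, let $C$ be the sum of the $16$
curves $C_{a,j}$, and put
$$h:=N+C,\qquad\eta:=N-C.$$
Lemma \ref{lemma: configuration} gives
\begin{equation}\label{eq: numbers}
\begin{array}{lll}
h\cdot N_a=2,&h\cdot C_{a,j}=2,&h^2=64,\\
\eta\cdot N_a=-6,&\eta\cdot C_{a,j}=6,&\eta^2=-192.
\end{array}
\end{equation}
It also gives
\begin{equation}\label{eq: betas}
\sum_{a,j}\beta_{a,j}=4h,\qquad\beta_{a,j}^2=-2,\qquad
\beta_{a,j}\cdot\beta_{a',l}\in\{0,1\}\ \mbox{ if }(a,j)\neq(a',l).
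\end{equation}
Indeed, the last product is $0$ if the two curves have a common component.
Otherwise it is $N_a\cdot C_{a',l}+N_{a'}\cdot C_{a,j}$, and these two terms
are not both $1$.

\subsection{The family $Y_t$ and the maps $f_t$}
Let $\omega$ be the class of a symplectic form on $Y$ and put
\begin{equation}\label{eq: period}
\omega_t:=\omega+t\eta+
\frac{96\,t^2}{\omega\cdot\overline\omega}\,\overline\omega.
\end{equation}
Then $\omega_t^2=0$, so \eqref{eq: period} is the period of a deformation
$\cY\ra\Delta$ of $Y$. By \eqref{eq: numbers},
\begin{equation}\label{eq: conditions}
\omega_t\cdot\beta_{a,j}=0,\qquad\omega_t\cdot C_{a,j}=6t.
\end{equation}
In particular $h\in\NS(Y_t)$. Since $h^2>0$, the surfaces $Y_t$ are projective.

\begin{theorem}\label{thm: self-map}
For every small $t\neq0$ there is a simple isogeny $f_t:Y_t\dra Y_t$ of degree
$9$ such that:
\begin{itemize}
\item[(a)] $f_t^*\omega_t=-3\omega_t$ and $f_t^*h=5h$;
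\item[(b)] its branch locus consists of $64$ distinct smooth rational curves,
of classes $\beta_{a,j}$;
\item[(c)] its monodromy group is $S_9$.
\end{itemize}
In particular there is no field strictly between $f_t^*\C(Y_t)$ and $\C(Y_t)$.
\end{theorem}
\proof By Lemmas \ref{lemma: configuration} and \ref{lemma: data} and by
\eqref{eq: conditions}, Theorem \ref{thm: deform} applies to $\varphi$ and to
the $16$ curves $C_{a,j}$. It gives a deformation $\cX$ of $Y$ and simple
isogenies $\varphi_t:X_t\dra Y_t$ of degree $9$.

We compute the period of $X_t$. One has $\varphi^*\omega=-3\omega$ and
$\varphi^*N=N$. By Lemma \ref{lemma: data}, $\varphi^*C_{a,j}=C_{a,j}+F_j$.
Summing over the $16$ curves and using \eqref{eq: fiber}, we obtain
$\varphi^*C=3C+4N$. Since $\pi_*D_{a,j}=C_{a,j}$, formula \eqref{eq: pullback}
gives $\varphi_t^*\omega=-3\omega$,
$\varphi_t^*\overline\omega=-3\overline\omega$ and
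\begin{align*}
\varphi_t^*\eta&=N-(3C+4N)+6C=-3\eta,\\
\varphi_t^*h&=N+(3C+4N)+2C=5h.
\end{align*}
So the period of $X_t$ is spanned by $\varphi_t^*\omega_t=-3\omega_t$. Thus
$\cX$ and $\cY$ are deformations of $Y$ with the same period map, and the local
Torelli theorem identifies them. Under this identification $\varphi_t$ becomes
a self-map $f_t$ of $Y_t$ which satisfies (a).

The $64$ classes $\beta_{a,j}$ are distinct by \eqref{eq: betas}, and (b)
follows. So over a general point of a branch curve the morphism $g_t$ has
exactly one ramification point, of index $2$, and the local monodromy is a
transposition. Since $Y_t$ is simply connected, the monodromy group is
generated by the conjugates of these transpositions. A transitive subgroup of
$S_9$ generated by transpositions is $S_9$, which proves (c). The last
statement holds because $S_8$ is a maximal subgroup of $S_9$.\endproof

\begin{remark}{\rm The isogeny $\varphi$ itself has monodromy group
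$K\rtimes\{\pm1\}$, of order $18$, and it factors through the Kummer surface of
each $A/K_j$. None of these four factorizations survives the
deformation.}\end{remark}

\subsection{The Galois closure and the iterates}
We fix a small $t\neq0$ and, in this subsection, we write $f$ for $f_t$ and
$g:Z\ra Y_t$ for $g_t$. We denote the exceptional curves by $E_p$ and their
images by $B_p$. Let $\Sigma\subset Z\times_{Y_t}Z$ be the closure of the
complement of the diagonal.

\begin{proposition}\label{prop: general type}
The surface $\Sigma$ is smooth, irreducible and of general type.
\end{proposition}
\proof It is irreducible because $S_9$ is doubly transitive. Let
$(x,x')\in\Sigma$. If $g$ is \'etale at $x$ or at $x'$, the fiber product is
smooth at $(x,x')$. If $x=x'\in E_p$, the fiber product has local equation
$z^2=z'^2$ and $\Sigma$ is the smooth branch $z'=-z$. In the remaining case
$x\in E_p$ and $x'\in E_q$ with $p\neq q$, because $g$ is injective on $E_p$.
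By \eqref{eq: betas} the curves $B_p$ and $B_q$ meet transversally. So the
local equations $z^2=b_p$, $z'^2=b_q$ define a smooth surface.

Let $q_1,q_2:\Sigma\ra Z$ be the projections, which are finite of degree $8$.
Put $E:=\sum_pE_p$ and $\Xi:=q_1^*E+q_2^*E$. Since $K_Z=E$, the class
$2K_\Sigma-\Xi$ is effective by the Hurwitz formula. We have $E^2=-64$ and
$g_*E=4h$. The fiber product is the sum of $\Sigma$ and of the diagonal, so
$q_{1*}q_2^*E=g^*g_*E-E$. Therefore
$$q_1^*E\cdot q_2^*E=(4h)^2-E^2=1088,\qquad
\Xi^2=2\cdot8\cdot(-64)+2\cdot1088=1152.$$
An effective divisor with positive self-intersection is big. So $\Xi$ is big,
and hence so is $K_\Sigma$.\endproof

\begin{theorem}\label{thm: exotic}
The Galois closure of $f$ is of general type, and $f^k$ is exotic for every
$k\geq1$. More precisely, if $f^k=\psi'\circ\psi$ for isogenies
$\psi:Y_t\dra W$ and $\psi':W\dra Y_t$ with $\deg\psi>1$, then $\psi$ is not
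classical.
\end{theorem}
\proof The Galois closure dominates $\Sigma$, which gives the first statement.

Since $\deg\psi>1$, there is a component $\Sigma'$ of $Y_t\times_WY_t$ other
than the diagonal. A general point $(x,x')\in\Sigma'$ satisfies $x\neq x'$ and
$f^k(x)=f^k(x')$. Let $m<k$ be the largest integer such that
$f^m(x)\neq f^m(x')$. Then $(x,x')\mapsto(f^m(x),f^m(x'))$ defines a rational
map $\Sigma'\dra\Sigma$. It is dominant, because its first component is
dominant and $\Sigma$ is an irreducible surface. By Proposition
\ref{prop: general type}, $\Sigma'$ is of general type. So $\psi$ is not
classical, by Lemma \ref{lemma: classical}.

If $f^k$ were a composition of classical isogenies, the first factor of degree
greater than one would give such a $\psi$, because isogenies of degree one are
isomorphisms.\endproof

\begin{corollary}\label{cor: dynamics}
The dynamical degrees of $f$ are $\lambda_1=5$ and $\lambda_2=9$. No iterate of
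$f$ preserves a pencil of curves.
\end{corollary}
\proof On $Y_t$ one has $4h=\sum_pB_p$ and $h\cdot B_p=4$, so $h$ is nef and
big. Since $f$ contracts no curve, $(f^k)^*h=(f^*)^kh=5^kh$. Thus
$\lambda_1=5$, while $\lambda_2=\deg f=9$.

Suppose that a dominant rational self-map of a surface preserves a pencil, with
degree $d$ on the base and $d'$ on the fibers. By the product formula of
\cite{DN}, its dynamical degrees are $\max(d,d')$ and $dd'$, so the first
divides the second. But $5^k$ does not divide $9^k$.\endproof

\subsection{The transcendental lattice of $Y_t$}

\begin{proposition}\label{prop: lattice}
For all but countably many $t$, one has $\rho(Y_t)=19$ and
$$T_{Y_t}\simeq M(-2),\quad\mbox{where}\quad
M=\left(\begin{array}{ccc}2&3&3\\3&2&3\\3&3&2\end{array}\right).$$
\end{proposition}
\proof By \eqref{eq: period}, for all but countably many $t$ the lattice
$T_{Y_t}$ is the primitive closure of $T_Y\oplus\Z\eta$, which has rank $3$.
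Let $s$ be the product of the reflections in the four curves $C_{a,1}$. It is
the identity on $T_Y$. By \eqref{eq: fiber} and \eqref{eq: numbers},
$$\eta=3N-2\sum_jF_j,\qquad s(\eta)=2(5F_1-F_2-F_3-F_4).$$
The orthogonal complement of the $N_a$ in $H^2(Y,\Z)$ is $H^2(A,\Z)(2)$, and
$F_j$ corresponds to $\Gamma_j$. So $T_{Y_t}\simeq L^\perp(2)$, where
$$L:=\{x\in\NS(A)\mid x\cdot(5\Gamma_1-\Gamma_2-\Gamma_3-\Gamma_4)=0\}$$
and the orthogonal complement is taken in $H^2(A,\Z)$.

The intersection matrix of the $\Gamma_j$ has determinant $-3$, so they form a
basis of $\NS(A)$. It follows that the classes $\Gamma_1+\Gamma_j$, $j=2,3,4$,
form a basis of $L$, with intersection matrix $M$. This lattice has signature
$(1,2)$ and discriminant group $\Z/8\Z$. The lattices $L^\perp$ and $M(-1)$
have the same signature and discriminant form, so they are isometric by
\cite[Corollary 1.13.3]{N1}.\endproof

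\section{Hodge isogenies and chains of isogenies}\label{sec: Hodge}
Two K3 surfaces $X$ and $Y$ are \emph{Hodge isogenous} if there is a Hodge
isometry $H^2(X,\Q)\simeq H^2(Y,\Q)$. By Witt's theorem this amounts to a Hodge
isometry $T_X\otimes\Q\simeq T_Y\otimes\Q$. A \emph{chain} joining $X$ and $Y$
is a sequence of K3 surfaces from $X$ to $Y$, with an isogeny in one direction
or the other between any two consecutive terms. It induces an isomorphism
$T_X\otimes\Q\simeq T_Y\otimes\Q$.

\begin{theorem}\label{thm: chain}
Let $X$ be a K3 surface with a genus one fibration and let $Y$ be any K3
surface. Then $X$ and $Y$ are Hodge isogenous if and only if they are joined by
a chain of isogenies of square degree. Moreover, every Hodge isometry
$T_X\otimes\Q\simeq T_Y\otimes\Q$ is induced, up to a rational factor, by such
a chain in which all the isogenies are of type {\rm(F)}.
\end{theorem}

We write $A_L$ for the discriminant group of an even lattice $L$. For a K3
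surface $S$ we identify $A_{T_S}$ with $A_{\NS(S)}$, which changes the sign of
the discriminant form. The proof uses the following known description of the
Jacobian fibration (see \cite{Mu}, \cite[Section 4]{Ma1} and
\cite[Chapter 11]{Hu1}), together with a lattice argument in the spirit of
\cite{N2}.

\begin{lemma}\label{lemma: Jacobian}
Let $e\in\NS(S)$ be primitive and isotropic, with $e\cdot\NS(S)=d\Z$ and $d>0$.
There are a K3 surface $J$ with $U\subset\NS(J)$ and an isogeny $j:S\dra J$ of
type {\rm(F)} and of degree $d^2$, such that $\frac1dj^*$ identifies $T_J$ with
the overlattice of $T_S$ defined by $e/d\in A_{\NS(S)}$.
\end{lemma}
\proof Reflections in $(-2)$-classes act trivially on $A_{\NS(S)}$. So, after
applying such reflections and changing sign, we may assume that $e$ is the
fiber class of a genus one fibration. Let $J$ be its Jacobian fibration, and
let $\mathcal{L}$ be a line bundle of degree $d$ on the fibers. Define
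$j(x):=\cO_{F}(dx)\otimes\mathcal{L}^{-1}|_F$, where $F$ is the fiber through
$x$. This map has degree $d^2$.

The surface $J$ is the moduli space of sheaves with Mukai vector $v=(0,e,0)$.
So a quasi-universal sheaf induces a Hodge isometry
$H^2(J,\Z)\simeq v^\perp/\Z v$, by \cite{Mu}. It identifies $T_J$ with the
projection to $T_S\otimes\Q$ of $(T_S\otimes\Q\oplus\Q e)\cap H^2(S,\Z)$, which
is the stated overlattice. Up to sign and to a constant cycle, the
corresponding correspondence sends the point $\cO_F(D)$ of $J$ to the
zero-cycle $D$. Its composition with $j$ is thus the multiplication by $\pm d$
on zero-cycles of degree zero, hence on $H^{2,0}(S)$, and hence on $T_S$. So
this isometry is $\pm\frac1dj^*$.\endproof

\begin{proof}[Proof of Theorem \ref{thm: chain}]
If $\psi$ is an isogeny of degree $d^2$, then $\frac1d\psi^*$ is a Hodge
isometry of the rational transcendental lattices. This gives one implication,
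as in \cite[Section 2.3]{CG}.

For the rest, put $V:=T_X\otimes\Q$. By a marked surface we mean a K3 surface
$S$ with a Hodge isometry $T_S\otimes\Q\simeq V$, so that $T_S$ is a lattice in
$V$. We write $S\sim S'$ if $S$ and $S'$ are joined by a chain of isogenies of
type (F) and of square degree which induces a rational multiple of the identity
of $V$. We must show that all marked surfaces are equivalent.

\emph{Step 1. If $T_S=T_{S'}$ in $V$ and $U\subset\NS(S)$, then $S\sim S'$.}
The group $A_{T_S}$ has at most $\rho(S)-2$ generators. By
\cite[Theorem 1.14.4]{N1}, the identity $T_S\ra T_{S'}$ extends to a Hodge
isometry of the second cohomology lattices. By the Torelli theorem, an
isomorphism $S\simeq S'$ then induces $\pm\mathrm{id}_V$.

\emph{Step 2. Every marked surface $S$ is equivalent to a marked surface $J$
such that $U\subset\NS(J)$ and $T_J$ is a maximal even lattice in $V$.} By
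Witt's theorem $\NS(S)\otimes\Q\simeq\NS(X)\otimes\Q$ is isotropic. By Lemma
\ref{lemma: Jacobian} we may therefore assume that $\NS(S)=U\oplus W$. Let
$u_1,u_2$ be the standard basis of $U$. If $T_S$ is not maximal, there is
$w\in W^\vee$ of prime order $p$ in $A_W$ with $w^2\in2\Z$. The vector
$$e:=p\left(u_1-\tfrac12w^2u_2+w\right)\in\NS(S)$$
is primitive and isotropic. It satisfies $e\cdot\NS(S)=p\Z$, and $e/p=w$ in
$A_{\NS(S)}$. So Lemma \ref{lemma: Jacobian} replaces $T_S$ by an overlattice
of index $p$. After finitely many such steps we reach a maximal lattice.

\emph{Step 3. Any two surfaces $J$ and $J'$ as in Step 2 are equivalent.} Write
$\NS(J)=U\oplus W$ and put $T:=T_J\cap T_{J'}$. The groups $H:=T_J/T$ and
$H':=T_{J'}/T$ are maximal isotropic subgroups of $A_T$, and $H\cap H'=0$. By
maximality, no non zero element of one is orthogonal to the other. So the
discriminant pairing between them is perfect.

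Write $H=\bigoplus_{i=1}^r\langle x_i\rangle$ with $x_i$ of order $m_i$, and
choose $y_i\in H'$ such that $x_i\cdot y_l=-\delta_{il}/m_i$ in $\Q/\Z$. We get
an orthogonal decomposition
$$A_T=\bigoplus_{i=1}^r\langle x_i,y_i\rangle\oplus A_0,
\qquad A_0\simeq A_{T_J}.$$
Let $L_i$ be the overlattice of $T$ defined by
$y_1,\ldots,y_i,x_{i+1},\ldots,x_r$, so that $L_0=T_J$ and $L_r=T_{J'}$. The
lattice $T_i:=L_{i-1}\cap L_i$ has discriminant group
$\langle x_i,y_i\rangle\oplus A_0$, and its discriminant form is opposite to
that of $U(m_i)\oplus W$. Glue these two lattices so that $x_i$ and $y_i$
correspond to $e_1/m_i$ and $e_2/m_i$, where $e_1,e_2$ is the standard basis of
$U(m_i)$. The result is an even unimodular lattice of signature $(3,19)$.

By the surjectivity of the period map, there is a marked surface $S_i$ with
$T_{S_i}=T_i$, with $\NS(S_i)=U(m_i)\oplus W$ and with this gluing. Apply Lemma
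\ref{lemma: Jacobian} to $e_1$ and to $e_2$. It shows that $S_i$ is equivalent
to two marked surfaces whose N\'eron--Severi groups contain $U$ and whose
transcendental lattices are $L_{i-1}$ and $L_i$. By Step 1,
$J\sim S_1\sim\cdots\sim S_r\sim J'$.
\end{proof}

\end{document}
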